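\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\interior}{int}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
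\newcommand{\sP}{\mathsf P}
\newcommand{\sK}{\mathsf K}
\newcommand{\sd}{\mathsf d}
\newcommand{\sv}{\mathsf v}
\newcommand{\Lip}{\mathrm{Lip}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Sharp estimates for lattice orbits]{Unconditional and sharp estimates for the distribution of lattice orbits in homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected semisimple real algebraic group, $\Gamma<G$ an arithmetic lattice, and $H<G$ a maximal connected subgroup which is semisimple without compact factors. We prove that expanding horospheres of $H$ equidistribute in $G/\Gamma$ at a polynomial rate unless they start near a periodic $H$-orbit of small volume. Nothing is assumed about the representation $\fg/\fh$, and no sum-product or decoupling estimate is used. This makes the Lin--Sarkar theorem on $\Gamma$-orbits in $G/H$ unconditional for all such triples. We also find the true rate in that theorem: for Diophantine orbits and balls of radius $T$, the error is of exact order $T^{-1/2}$, of exact order $T^{-1}$, or exponentially small, according to a root-theoretic criterion.
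\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $G$ be a connected semisimple real algebraic group and $\Gamma<G$ a lattice. Let $H<G$ be a nontrivial connected semisimple subgroup without compact factors whose Lie algebra $\fh$ is a maximal proper subalgebra of $\fg$. Fix a Cartan involution preserving $\fh$, let $K<G$ be the associated maximal compact subgroup, and put $o=K\in G/K$. We use the metrics and the measures $\mu_G,\mu_H,\mu_{G/H}$ given by the Killing form. The metric on $G$ is taken right invariant, so it descends to $X=G/\Gamma$. For $S\subset G$ write $S_T=\{g\in S:d(o,go)<T\}$.

Gorodnik--Weiss described how a dense $\Gamma$-orbit fills $G/H$. For $y_0=g_0H$ put
\begin{equation}\label{eq:nu}
d\hat\nu_{y_0}(gH)=\frac1{\vol(X)}\lim_{T\to\infty}\frac{\mu_H\{h:d(o,ghg_0^{-1}o)<T\}}{\mu_H(H_T)}\,d\mu_{G/H}(gH),
\end{equation}
and for $\psi\in C_{\mathrm c}(G/H)$ consider the error
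\[
\mathcal E_T(\psi,y_0)=\frac1{\mu_H(H_T)}\sum_{\gamma\in\Gamma_T}\psi(\gamma y_0)-\hat\nu_{y_0}(\psi).
\]

\begin{theorem}[\cite{GW07}]
If $\Gamma y_0$ is dense in $G/H$, then $\mathcal E_T(\psi,y_0)\to0$ as $T\to\infty$.
\end{theorem}

Lin--Sarkar \cite{LS24} made this effective under an equidistribution hypothesis for horospheres of $H$, which they call Hypothesis Shah-EE. Unless $x_0=g_0^{-1}\Gamma$ is very close to a periodic $H$-orbit of volume at most $R$, their bound for $\chi$-H\"older $\psi$ is $R^{-\chi\kappa}$ if $G$ has real rank one, and
\begin{equation}\label{eq:old}
T^{-\frac1{2\dim(G)+5}}+R^{-\chi\kappa}
\end{equation}
otherwise. Lin \cite{Lin25} obtained the same bounds unconditionally for arithmetic $\Gamma$ when $\fg/\fh$ is an irreducible representation of $H$ satisfying a nondegeneracy condition with respect to Schubert varieties.

In this paper we remove the hypothesis for all pairs $(G,H)$ as above and all arithmetic lattices, and we replace the power of $T$ in \eqref{eq:old} by the optimal one. We begin with examples.

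\subsection{Special theorem: three rates of convergence}
Call $y_0=g_0H$ \emph{Diophantine} if there is $\sigma>0$ such that $d(x_0,x)\ge\sigma^{-1}(1+\vol(Hx))^{-\sigma}$ whenever $Hx$ is periodic. The number of periodic orbits of volume at most $R$ grows polynomially \cite[Theorem 5]{SS22}, so almost every $y_0$ is Diophantine by the Borel--Cantelli lemma.

\begin{theorem}\label{thm:special}
Let $\Gamma<G$ be an irreducible lattice, $y_0$ be Diophantine, and $\psi\ge0$ be a nonzero compactly supported H\"older function. In each case below there is $c>0$ such that, as $T\to\infty$:
\begin{enumerate}
\item $\mathcal E_T(\psi,y_0)=-cT^{-1/2}+O(T^{-1})$ for $(\SL_{2p}(\R),\SO(p,p)^\circ)$, $p\ge2$;
\item $\mathcal E_T(\psi,y_0)=-cT^{-1}+O(T^{-2})$ for $(\SL_{p+q}(\R),\SO(p,q)^\circ)$, $p>q\ge1$, for the diagonal in $\SL_2(\R)\times\SL_2(\R)$, and for the principal $\SL_2(\R)$ in $\Sp_{2n}(\R)$, $n\ge2$;
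\item $\mathcal E_T(\psi,y_0)=O(e^{-cT})$ for $(\SL_n(\mathbb C),\SL_n(\R))$, $n\ge3$.
\end{enumerate}
\end{theorem}

For the diagonal in $\SL_2(\R)\times\SL_2(\R)$, \eqref{eq:old} gives $T^{-1/17}$. In the symplectic example $\fg/\fh$ has $n-1$ irreducible components, so \cite{Lin25} does not apply for $n\ge3$.

\subsection{General theorem}
Let $\fa\subset\fh$ be a Cartan subspace of $H$, with closed positive chamber $\fa^+$ and half sum of positive roots $\rho_H$. Let $v_H\in\interior(\fa^+)$ be the unit vector at which $\rho_H$ is largest. Call $(G,H)$ \emph{singular} if some nonzero weight of $\fa$ in $\fg$ vanishes at $v_H$. Put
\[
\vartheta=\begin{cases}
\frac12&\text{if $(G,H)$ is singular},\\
1&\text{if it is not, and $H$ has smaller real rank than $G$},\\
\infty&\text{if it is not, and the real ranks are equal},
\end{cases}
\]
with the convention $T^{-\infty}=0$. For an irreducible representation $V$ of $H$ and $v\in\fa^+$, let $\lambda_V(v)$ be the largest eigenvalue of $v$ on $V$. Let $\lambda(v)$ be the minimum of $\lambda_V(v)$ over the irreducible components of $\fg/\fh$.

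\begin{theorem}\label{thm:main}
Suppose $\Gamma$ is arithmetic. There are $\kappa>0$ and measures $\nu'_{y_0}$ on $G/H$, whose densities are continuous and, if $\vartheta<\infty$, positive almost everywhere, with the following property. Let $\Omega\subset G$ be compact, $\varepsilon\in(0,1)$, $g_0\in\Omega$, $x_0=g_0^{-1}\Gamma$, and $y_0=g_0H$. If $R\gg_{\Omega,\varepsilon}1$ and $T\gg_{\Omega,\varepsilon}\log R$, then (1) or (2) holds.
\begin{enumerate}
\item For all $\chi\in(0,1]$ and $\psi\in C^{0,\chi}(G/H)$ supported in $\Omega H$,
\[
\bigl|\mathcal E_T(\psi,y_0)+T^{-\vartheta}\nu'_{y_0}(\psi)\bigr|\ll_{\Omega,\varepsilon}\|\psi\|_{C^{0,\chi}}\bigl(T^{-2\vartheta}+R^{-\chi\kappa}\bigr).
\]
\item Some periodic orbit $Hx$ has $\vol(Hx)\le R$ and $d(x_0,x)\le e^{-(1-\varepsilon)\lambda(v_H)T}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
If $\Gamma$ is arithmetic, $y_0$ is Diophantine, and $\psi$ is compactly supported and H\"older, then $\mathcal E_T(\psi,y_0)=-T^{-\vartheta}\nu'_{y_0}(\psi)+O(T^{-2\vartheta}+e^{-cT})$ for some $c>0$. In particular the exponent $\vartheta$ is optimal.
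\end{corollary}

\begin{remark}
By Margulis' arithmeticity theorem, all irreducible lattices in higher rank are covered. We do not treat nonarithmetic lattices; for those in $\SL_2(\mathbb C)$ see Solan \cite{Sol24}. Compact factors of $H$ must be excluded. Indeed, let $H=\SO(3)\times\SO(2,1)^\circ$ in $\SO(5,1)^\circ$ and let $\SO(2,1)^\circ x_0$ be dense in a periodic $\SO(3,1)^\circ$-orbit. Then $Hx_0$ is neither closed nor dense.
\end{remark}

\subsection{On Hypothesis Shah-EE}
Most of the paper is devoted to the next theorem, which takes the place of the hypothesis. Write $a_v=\exp(v)$. Let $U<H$ be the maximal horospherical subgroup expanded by $\interior(\fa^+)$, let $B^U_\rho=\exp\{w\in\fu:\|w\|<\rho\}$, and normalize the Haar measure $dm_U(u)=du$ by $m_U(B_1^U)=1$. Let $m$ be the invariant probability measure on $X$, and put $\hgt(x)=\min\{\|\Ad_g\|:g\Gamma=x\}$. A \emph{regular cone} is a closed cone contained in $\interior(\fa^+)\cup\{0\}$. Lipschitz norms include the supremum norm.

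\begin{theorem}\label{thm:EE}
Suppose $\Gamma$ is arithmetic. There is $\kappa_0>0$ with the following property. Let $\cC$ be a regular cone, $\varepsilon\in(0,1)$, $x_0\in X$, $R\gg_{\cC,\varepsilon}\hgt(x_0)^{1/\kappa_0}$, and $v\in\cC$ with $\|v\|\gg_{\cC,\varepsilon}\log R$. Then (1) or (2) holds.
\begin{enumerate}
\item For all Lipschitz functions $\phi$ on $X$ and $\varphi$ on $B^U_1$,
\[
\Bigl|\int_{B_1^U}\phi(a_vux_0)\varphi(u)\,du-\int_X\phi\,dm\int_{B_1^U}\varphi\,du\Bigr|\le\|\phi\|_\Lip\|\varphi\|_\Lip R^{-\kappa_0}.
\]
\item Some periodic orbit $Hx$ has $\vol(Hx)\le R$ and $d(x_0,x)\le e^{-(1-\varepsilon)\lambda(v)}$.
\end{enumerate}
\end{theorem}

The formulation differs slightly from that in \cite{LS24}, where the distance in (2) is expressed through the roots of $H$. Theorems of this type are due to Lindenstrauss--Mohammadi--Wang \cite{LMW22} and Lindenstrauss--Mohammadi--Wang--Yang \cite{LMWY25} in absolute rank two, and to Lin \cite{Lin25} under the two conditions mentioned above (he also allows perfect $G$ and nonregular $v$). Lindenstrauss--Mohammadi--Yang \cite{LMY26} sketch a proof for products of $\SL_2$ factors, where $H$ need not be maximal. All these works gain dimension from projection theorems.

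\subsection{Outline of the proof}
We keep the three phases of \cite{BFLM11,LMW22}: positive dimension, nearly full dimension, equidistribution. The second phase, Parts 2 and 3 below, is carried out by a different method.

\emph{Part 1.} A horosphere which starts away from small periodic orbits mostly stays away from them, and acquires positive dimension transverse to $H$. We give short proofs along the lines of \cite{EMV09,LM23,LMW22,SS22}.

\emph{Part 2.} If a set $S$ carries a nonnegligible part of the horosphere, then at an earlier time so does a set $S'$ whose thickening along $H$ is hardly larger than $S$ at the scale $\delta$ under study. This is a quantitative analogue of the entropy argument of Margulis--Tomanov \cite{MT94}, and is related to the subcritical estimates of B\'enard--He \cite{BH24} and Lin \cite{Lin25}. We prove it with a martingale modelled on Ar{\i}kan's polarization \cite{Ari09}.

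\emph{Part 3.} We choose $S$ of nearly minimal size among all sets carrying a nonnegligible part of \emph{any} long horosphere with a Diophantine base point. Positive dimension and Ratner's shearing \cite{Rat90} give an element $z$, not too close to $H$, such that the thickening of $S'$ and its translate by $z$ share a nonnegligible part of another long horosphere. By minimality they share a large part of their volume. Thus minimality replaces the effective ergodic theorem of \cite{EMV09}. Since $H$ and $z^{-1}Hz$ generate $G$, the set $S$ must be large.

\emph{Part 4.} The spectral gap turns this into Theorem \ref{thm:EE}, as in \cite{Ven10,LMW22}.

\emph{Part 5.} We compute the volume of skew balls up to an exponentially small error, and arrange the duality argument of \cite{GW07,LS24} so that no power of $T$ is lost.

\subsection{Notation for constants}
The letters $c,C$ denote positive constants which may change from line to line. They, and the constants implicit in $O$, $\ll$, $\asymp$, depend only on $(G,H,\Gamma)$ unless indicated otherwise. In a hypothesis, $a\gg b$ means that $a/b$ is sufficiently large. In Sections \ref{sec:prelim}--\ref{sec:EE}, $\Gamma$ is arithmetic and $s$ is a real parameter. It is taken sufficiently large in terms of the integer parameters $k,k',l,N$, independently of all points, sets and times.

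\subsection{Organization of the paper}
Section \ref{sec:prelim} collects the results we quote. Parts 1--4 occupy Sections \ref{sec:closing}--\ref{sec:EE}, and Part 5 occupies Sections \ref{sec:volume} and \ref{sec:duality}.

\section{Preliminaries}\label{sec:prelim}
We write $gw=\Ad_g(w)$, $\|g\|=\|\Ad_g\|$, $e^w=\exp(w)$ and $K_H=K\cap H$. The open balls about the identity in $G$ and $H$ are $B_\rho$ and $B_\rho^H$. Let $P^-<H$ be the minimal parabolic subgroup opposite to $U$. It is not expanded by conjugation by $a_v$, $v\in\fa^+$, and $P^-U$ is open and conull in $H$. We fix $\mathbf a\in\interior(\fa^+)$ with $\|\ad\mathbf a\|=1$ and put $a_t=a_{t\mathbf a}$ for $t\in\R$.

\subsection{The subgroup $H$}
Write $\fg=\fh\oplus\fr$ orthogonally, and $w=w_\fh+w_\fr$ accordingly. Decompose further into irreducible representations, $\fh=\bigoplus_{i\in I_\fh}V_i$ and $\fr=\bigoplus_{i\in I_\fr}V_i$, and put $I=I_\fh\sqcup I_\fr$. No $V_i$ is trivial: if $w\ne0$ commuted with $\fh$, maximality would give $\fg=\fh\oplus\R w$. Hence $\fh$ is its own normalizer, $H$ projects nontrivially to each simple factor of $G$, and $G$ has no compact factors. Since $H$ has no compact factors, $\lambda_V>0$ on $\interior(\fa^+)$ for each nontrivial irreducible $V$.

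We use the following sublevel estimate \cite[Proposition 3.4]{KM98}. Fix a finite-dimensional space of real analytic functions on a connected Lie group and a bounded open set $\mathcal B$. Then every nonzero $F$ in the space satisfies
\begin{equation}\label{eq:remez}
\vol\{b\in\mathcal B:|F(b)|\le\epsilon\sup\nolimits_{\mathcal B}|F|\}\ll\epsilon^c,
\end{equation}
with constants depending only on the space and $\mathcal B$.

\begin{lemma}\label{lem:expand}
Let $V$ be an irreducible representation of $H$. For $v\in\fa^+$ and $w\in V$, we have, with constants depending on $V$,
\[
m_U\{u\in B_4^U:\|a_vuw\|<\epsilon e^{\lambda_V(v)}\|w\|\}\ll\epsilon^c.
\]
\end{lemma}

\begin{proof}
Let $\|w\|=1$. The highest restricted weight component of $uw$ is a polynomial in $u$. If it vanished identically, then $P^-Uw$, and hence $Hw$, would lie in the sum of the other weight spaces. By compactness its supremum on $B_4^U$ is $\gg1$. Apply \eqref{eq:remez}.
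\end{proof}

Let $v$ be a sufficiently long vector in a regular cone and let $u_1,u_2,\dots$ be independent and uniform in $B_1^U$. Then $a_vu_j\cdots a_vu_1=a_{jv}u^{(j)}$, where $u^{(j)}$ is the product of a uniformly small element independent of $u_1$ and of $u_1$. Therefore
\begin{equation}\label{eq:law}
m_U|_{B_{1/2}^U}\le\text{law of }u^{(j)}\le m_U|_{B_2^U}.
\end{equation}
For $v=s\mathbf a$ we denote the Markov kernel of this walk by
\[
\sP(x,S)=m_U\{u\in B_1^U:a_sux\in S\}.
\]

\subsection{Lattices}
In proving Theorem \ref{thm:EE} we may pass to a subgroup of finite index in $\Gamma$. By arithmeticity we then have a compact semisimple Lie algebra $\fc$, possibly zero, a lattice $\tilde\fg_\Z\subset\tilde\fg=\fg\oplus\fc$ closed under the bracket, and a homomorphism $\gamma\mapsto\tilde\gamma$ from $\Gamma$ onto a finite index subgroup of $\operatorname{Aut}(\tilde\fg_\Z)$. Here $\tilde\gamma$ acts by $\Ad_\gamma$ on $\fg$ and orthogonally on $\fc$. We let $G$ act trivially on $\fc$.

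The injectivity radius at $x$ is $\gg\hgt(x)^{-C}$. So $g\mapsto gx$ has multiplicity $\ll\hgt(x)^C$ on a fixed bounded subset of $G$. By reduction theory \cite{Bor69}, $g\tilde\fg_\Z$ contains a nonzero vector of length $\ll\hgt(g\Gamma)^{-c}$.

\begin{lemma}\label{lem:nondiv}
For $x\in X$, $v\in\fa^+$ and $\sK\ge1$, we have
\[
m_U\{u\in B_4^U:\hgt(a_vux)>\sK\}\ll\hgt(x)^C\sK^{-c}.
\]
\end{lemma}

\begin{proof}
Let $x=g\Gamma$ with $\|g\|=\hgt(x)$. By Lemma \ref{lem:expand}, every nonzero integral $w\in\bigwedge^*\tilde\fg$ satisfies $\sup_{u\in B_4^U}\|a_vugw\|\ge\rho$, where $\rho\asymp\hgt(x)^{-C}$. Under this condition, \cite[Theorem 5.2]{KM98} states that $a_vug\tilde\fg_\Z$ has a nonzero vector shorter than $\epsilon$ only for a set of $u\in B_4^U$ of measure $\ll(\epsilon/\rho)^c$.
\end{proof}

\begin{lemma}\label{lem:gap}
If $\int\phi\,dm=0$ and $t\ge0$, then $F(y)=\int_{B_1^U}\phi(a_tuy)\,du$ satisfies $\|F\|_2\ll e^{-ct}\|\phi\|_\Lip$.
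\end{lemma}

\begin{proof}
Irreducible lattices in semisimple groups without compact factors have a strong spectral gap; see \cite{KM99} and the introduction of \cite{KS09}. Applying this to the irreducible factors of $\Gamma$ and smoothing $\phi$ gives $|\langle\phi\circ g,\phi\rangle|\ll(\min_i\|g_i\|)^{-c}\|\phi\|_\Lip^2$, where $g_i$ are the simple components of $\Ad_g$. Now $\|F\|_2^2$ is the average of these coefficients at $g=a_tu(u')^{-1}a_{-t}$. Since $U$ projects nontrivially to each simple factor, $\min_i\|g_i\|\gg e^{ct}$ outside a set of $(u,u')$ of measure $\ll e^{-ct}$.
\end{proof}

Finally we record a consequence of Cramer's rule.

\begin{lemma}\label{lem:cramer}
Let $F\subset\R^n$ be the common kernel of a family of integer matrices $\mathsf A$ with entries at most $\sK$ in size. Then $F$ has an integral basis of norm $\ll_n\sK^n$, and $\dist(w,F)\ll_n\sK^n\sup_{\mathsf A}\|\mathsf Aw\|$ for all $w$.
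\end{lemma}

\section{Avoidance of periodic orbits and initial dimension}\label{sec:closing}
For a rational subspace $\fl\subset\tilde\fg$, let $\sv_\fl\in\bigwedge^{\dim\fl}\tilde\fg_\Z$ be its primitive Pl\"ucker vector. For $Q\ge2$, let $Y_Q$ be the union of the periodic orbits $Hg\Gamma$ for which there is a rational subspace $\fl=g^{-1}\fh\oplus\fc'$, with $\fc'\subset\fc$, such that $\|g\sv_\fl\|\le Q$. This condition depends only on $Hg\Gamma$. Put $\sd_Q(x)=\min\{1,d(x,Y_Q)\}$. With a constant $D$ chosen below, define for $k\in\mathbb N$
\[
\cR_k=\{x:\hgt(x)\le e^{s/k},\ \sd_{e^{ks}}(x)\ge e^{-Dks}\},\qquad X_s=\{x:\hgt(x)\le e^s\}.
\]
In this section we prove the following.

\begin{proposition}\label{pro:regular}
There are integers $D,A\ge1$ with the following properties.
\begin{enumerate}
\item If $v$ lies in a regular cone $\cC$, $\varepsilon\in(0,1)$, and $\sd_{e^{ks}}(x)\ge e^{-(1-\varepsilon)\lambda(v)}$, then
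\[
m_U\{u\in B_4^U:a_vux\notin\cR_k\}\ll_{\cC,\varepsilon}\hgt(x)^Ce^{-cs/k}.
\]
\item If $k'\ge Ak$, $x\in B_1^H\cR_{k'}$ and $t\ge Ak's$, then
\[
m_U\{u\in B_4^U:a_tux\notin\cR_k\}\le e^{-s/(Ak)}.
\]
\item If $l\ge A$ and $y\in\cR_{Al}$, then $\sP^l(y,B_1^HB_{e^{-A^3ls}}p)\le e^{-ls/A}$ for all $p\in X$.
\item If $\hgt(x)\le e^{s/A}$, then $\sP^j(x,X\setminus X_s)\le e^{-2s/A}$ for all $j\ge0$.
\end{enumerate}
\end{proposition}

\subsection{Isolation and avoidance}

\begin{lemma}\label{lem:isolation}
Let $y\in Y_Q$. If $0\ne w\in\fr$ and $e^wy\in Y_Q$, then $\|w\|\gg(Q\hgt(y))^{-C}$. Moreover, $\vol(Hy)\ll(Q\hgt(y))^C$.
\end{lemma}

\begin{proof}
Let $y=g\Gamma$ with $\|g\|=\hgt(y)$. We may assume $w$ is small, so that $e^{-w}\fh\ne\fh$. Let $\fl,\fl'$ be rational subspaces attached to $g$ and $e^wg$. Some unit vector of $g^{-1}\fh$ is orthogonal to $\fl\cap\fl'$. It lies in $\fl$ and within $O(\|g\|^2\|w\|)$ of $\fl'$. Lemma \ref{lem:cramer}, applied to exterior multiplication by $\sv_\fl$ and $\sv_{\fl'}$, gives the first claim.

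By Lemma \ref{lem:nondiv} there is $\sK\ll\hgt(y)^C$ such that, for every $t\ge0$, we have $\hgt(a_tuhy)\le\sK$ for at least half of $(u,h)\in B_1^U\times B_1^H$. The flow $a_t$ is ergodic on $Hy$ by Moore's theorem, so at least half of the volume of $Hy$ has height at most $\sK$. By the first claim, the tube of radius $\asymp(Q\sK)^{-C}$ in the direction $\fr$ around this part is embedded in $X$. Its volume is at most $\vol(X)$, which proves the second claim.
\end{proof}

\begin{lemma}\label{lem:avoid}
There are $c,C$ such that for all $v$ in a regular cone $\cC$, $\varepsilon\in(0,1)$, and $x\in X$,
\[
\int_{B_4^U}\sd_Q(a_vux)^{-c}\,du\ll_{\cC,\varepsilon}e^{-c(1-\varepsilon)\lambda(v)}\sd_Q(x)^{-c}+(Q\hgt(x))^C.
\]
\end{lemma}

\begin{proof}
First let $\tau\le\|v\|\le2\tau$, with $\tau$ large in terms of $\cC,\varepsilon$. Suppose $\sd_Q(x)\le C_\tau^{-1}(Q\hgt(x))^{-C}$ for suitable $C$ and $C_\tau$. Write $x=e^wy$ with $y\in Y_Q$, $w\in\fr$ and $\|w\|\asymp\sd_Q(x)$. By Lemma \ref{lem:isolation}, $\sd_Q(a_vux)\asymp\|a_vuw\|$ for $u\in B_1^U$, with constants independent of $\tau$. By Lemma \ref{lem:expand}, $\int_{B_1^U}\|a_vuw\|^{-c}du\ll e^{-c\lambda(v)}\|w\|^{-c}$ for small $c$. For the remaining $x$ we use $\sd_Q(a_vux)\gg_\tau\sd_Q(x)$. In both cases
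\[
\int_{B_1^U}\sd_Q(a_vux)^{-c}\,du\le e^{-c(1-\varepsilon)\lambda(v)}\sd_Q(x)^{-c}+O_\tau\bigl((Q\hgt(x))^{Cc}\bigr).
\]
Iterate this $j$ times. If $c$ is small, the expectation of $\hgt^{Cc}$ at each step is at most a fixed power of $2\hgt(x)$, by \eqref{eq:law} and Lemma \ref{lem:nondiv}. By \eqref{eq:law} we obtain the lemma for $jv$ with $B_{1/2}^U$ in place of $B_4^U$. Finitely many right translates of $B^U_{1/2}$ cover $B^U_4$. Vectors shorter than $\tau$ need no argument.
\end{proof}

\subsection{A closing lemma}

\begin{lemma}\label{lem:closing}
There is $C_1$ such that the following holds. Let $t\ge C_1$, $Q=e^{C_1t}$, $\hgt(y)\le e^t$, and $\rho<Q^{-1}\sd_Q(y)$. For every $p\in X$, the set $E=\{u\in B_2^U:a_tuy\in B_1^HB_\rho p\}$ satisfies $m_U(E)\ll\hgt(y)^Ce^{-ct}$.
\end{lemma}

\begin{proof}
We take $C_1$ much larger than the exponents $C$ below. Let $y=g\Gamma$ with $\|g\|\le e^t$ and fix $u_0\in E$. For $u\in E$ there are $b_u\in B_2^H$ and $\gamma_u\in\Gamma$ with $a_tug\in B_{C\rho}b_ua_tu_0g\gamma_u$. Thus
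\[
g\gamma_ug^{-1}\in B_{e^{Ct}\rho}h_u,\qquad h_u=(b_ua_tu_0)^{-1}a_tu\in H,
\]
and $h_u,\tilde\gamma_u$ have norm at most $e^{Ct}$.

\emph{Step 1. Exact stabilizers.} Let $d=\dim H$, let $\sv$ be a unit vector in $\bigwedge^d\fh$, and let $F\subset\bigwedge^d\tilde\fg$ be the space fixed by all $\tilde\gamma_u$. Each $\tilde\gamma_u$ moves $g^{-1}\sv$ by at most $e^{Ct}\rho$. The summand $\bigwedge^d\fg$ and its orthogonal complement are invariant. So by Lemma \ref{lem:cramer} there is $\sv'\in\bigwedge^d\fg$, fixed by all $g\gamma_ug^{-1}$, with $\|\sv'-\sv\|\le e^{Ct}\rho$.

Let $\mathsf N$ be an $H$-invariant complement to $\fr\sv$ in $\bigwedge^d\fg$. As $\fh$ is its own normalizer, $(w,\mathsf n)\mapsto e^w(\sv+\mathsf n)$ is a diffeomorphism near $0\in\fr\times\mathsf N$. Write $\sv'=e^w(\sv+\mathsf n)$ with $\|w\|,\|\mathsf n\|\le e^{Ct}\rho$, and put $g'=e^{-w}g$. The element $g'\gamma_ug'^{-1}$ fixes $\sv+\mathsf n$. It has the form $e^{w_u}h'_u$ with $w_u\in\fr$, $\|w_u\|\le e^{Ct}\rho$ and $h_u'\in B^H_{e^{Ct}\rho}h_u$. Hence $e^{w_u}(\sv+h'_u\mathsf n)=\sv+\mathsf n$. Since $h'_u\mathsf n$ is still small, $w_u=0$. So the elements $g'\gamma_ug'^{-1}$ generate a discrete subgroup $\Delta<H$, and
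\begin{equation}\label{eq:returns}
a_tE\subset B_3^Ha_tu_0\Delta.
\end{equation}

\emph{Step 2. $\Ad\Delta$ is not Zariski dense in $\Ad H$.} Suppose it is, and put $\fh'=g'^{-1}\fh$. The Zariski closure of $\langle\tilde\gamma_u\rangle$ is a $\mathbb Q$-group whose Lie algebra lies in $\fh'\oplus\fc$ and projects onto $\fh'$. As $\fh'$ has no compact factors, this algebra contains $\fh'$. The integer points are Zariski dense, so the identity component has no rational characters. By the Borel--Harish-Chandra theorem, $Hg'\Gamma$ is periodic. The annihilator $\fl\subset\tilde\fg$ of $F$ is rational and contains $\fh'$. It lies in $\fh'\oplus\fc$ because $g'^{-1}\sv\in F$. Two applications of Lemma \ref{lem:cramer} give $\|\sv_\fl\|\le e^{Ct}$. Thus $g'\Gamma\in Y_Q$ and $\sd_Q(y)\le Q\rho$, a contradiction.

\emph{Step 3. A spectral bound on $H/\Delta$.} Let $\mathfrak d\subsetneq\fh$ be the Lie algebra of the Zariski closure of $\Ad\Delta$. If $\mathfrak d$ is not an ideal, it defines a line in $\bigwedge^*\fh$ invariant under $\Delta$ but not under $H$. If it is an ideal, then $\Delta$ acts on the complementary ideal through a finite group. So it fixes a positive definite form there, which $H$ does not fix. Projecting along the $H$-fixed vectors, we find in both cases a $\Delta$-invariant line $\R\mathsf e$ in a representation of $H$ which is independent of $\Delta$ and has no nonzero fixed vector.

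For $z=h_0\Delta$ and $h\in H$ put $\omega(h,z)=(\|h_0\mathsf e\|/\|hh_0\mathsf e\|)^c$. This is well defined, and $\omega(h,z)\omega(h^{-1},hz)=1$. Let $\sigma$ be the law of $ba_tb'$, with $b,b'$ independent and uniform in a large fixed ball of $H$. For small $c$, Lemma \ref{lem:expand} and its analogue for the opposite chamber show that the $\sigma$-integrals of $\omega(h,z)$ and of $\omega(h^{-1},z)$ are $\ll e^{-ct}$, uniformly in $z$. By Cauchy--Schwarz, for $f_1,f_2\ge0$ on $H/\Delta$,
\begin{align*}
\iint f_1(z)f_2(hz)\,d\sigma\,dz
&\le\Bigl(\iint f_1(z)^2\omega(h,z)\Bigr)^{\frac12}\Bigl(\iint f_2(hz)^2\omega(h^{-1},hz)\Bigr)^{\frac12}\\
&\ll e^{-ct}\|f_1\|_2\|f_2\|_2.
\end{align*}
Let $f_1,f_2$ be the indicators of $B_1^H\Delta$ and $B_C^Ha_tu_0\Delta$. If $z=h_0\Delta$ with $h_0\in B_1^H$ and $b'\in(P^-\cap B_1^H)Eh_0^{-1}$, then $f_2(ba_tb'z)=1$ by \eqref{eq:returns}. So the left side is $\gg m_U(E)\|f_1\|_2^2$. Finally $\|f_2\|_2\ll1$, and $\|f_1\|_2\gg\hgt(y)^{-C}$ because $\Delta$ fixes $g'\Gamma$.
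\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:regular}]
Choose $D$ with $cD\ge C+1$, for the constants of Lemma \ref{lem:avoid}. Then (1) follows from that lemma, Markov's inequality and Lemma \ref{lem:nondiv}. Now take $A$ large. In (2) we have $\sd_{e^{ks}}(x)\gg e^{-Dk's}$ and $\hgt(x)\ll e^{s/(Ak)}$, so (2) follows from (1) with $\varepsilon=\frac12$. Property (3) follows from \eqref{eq:law} and Lemma \ref{lem:closing} with $t=ls$, once $A\ge C_1$ and $A^3>DA+C_1$. Property (4) follows from Lemma \ref{lem:nondiv}.
\end{proof}

\section{Saturation along $H$}\label{sec:saturation}
In this section and the next, $N$ is a sufficiently large integer, and
\[
\delta=e^{-Ns},\qquad M=N^{2/3}.
\]
The constants $c,C$ do not depend on $N$. We prove the following.

\begin{proposition}\label{pro:saturation}
There are $J\in\mathbb N$ and $\eta>0$, depending on $N$, with the following property. If $\hgt(x)\le e^{s/A}$, $n\ge J$, and $S\subset X$ is measurable, then there is a Borel set $S'\subset X_s$ with
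\[
\sP^{n-J}(x,S')\ge\sP^n(x,S)-e^{-\eta s},\qquad m(B_2^HB_{e^s\delta}S')\le e^{CMs}m(B_\delta S).
\]
\end{proposition}

Let $x_j$ be the walk started at $x$, and $\nu_j=\sP^j(x,\cdot)$ its law. For random variables we write $\Xi\preceq\Xi'$ if for every $\epsilon>0$ there is $\eta>0$ such that $\mathbb P(\Xi>\Xi'+\epsilon s)\le e^{-\eta s}$ for large $s$, uniformly in $x$, $S$ and the time. A bounded number of these relations can be added or chained. In proving them we may assume $x_j\in X_s$, by Proposition \ref{pro:regular}(4).

\subsection{Densities on boxes}
For $r\in\R^I$ put $\Lambda_r=\{w\in\fg:\|w_i\|\le e^{-r_is}\text{ for all }i\}$, where $w_i\in V_i$ are the components of $w$. Adding a number to $r$ means adding it to each coordinate. Call $r$ \emph{admissible} if all $r_i\ge10$ and
\[
r_i+r_{i'}\ge r_{i''}+10\qquad(i,i'\in I_\fr,\ i''\in I).
\]
Fix such an $r$. Since $[\fh,V_i]\subset V_i$, we have $[\Lambda_{r-3},\Lambda_{r-3}]\subset C\Lambda_{r+4}$. The Campbell--Hausdorff series therefore gives
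\begin{equation}\label{eq:BCH}
e^we^{w'}\in\exp(w+w'+\Lambda_{r+3})\qquad(w,w'\in\Lambda_{r-3}).
\end{equation}
Also, $w\mapsto e^wy$ is injective on $\Lambda_{r-3}$ for $y\in X_s$. A \emph{box} is a closed symmetric convex set $L$ with $\Lambda_{r+2}\subset L\subset\Lambda_{r-2}$. For a probability measure $\nu$ on $X$ put
\[
f_\nu(y,L)=\log\frac{\nu(e^Ly)}{\vol(L)}.
\]

\begin{lemma}\label{lem:density}
Let $\nu,\nu'$ be probability measures on $X$ and $L,L'$ be boxes.
\begin{enumerate}
\item If $L\subset L'$, then $\int\exp\bigl(f_{\nu'}(y,L')-f_\nu(y,L)\bigr)\,d\nu(y)\ll1$.
\item We have
$\displaystyle\int_{X_s}\frac{\nu(e^Ly)\,\nu(e^{L'}y)}{\nu(e^{3(L\cap L')}y)\,\nu(e^{4(L+L')}y)}\,d\nu(y)\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Fubini, the integral is
\[
\frac{\vol(L)}{\vol(L')}\int\int_{e^{L'}y'}\frac{d\nu(y)}{\nu(e^Ly)}\,d\nu'(y').
\]
Cover $L'$ by $O(\vol(L')/\vol(L))$ translates of $L/4$. This cuts $e^{L'}y'$ into pieces, and by \eqref{eq:BCH} a piece is contained in $e^Ly$ for each of its points $y$. So each piece contributes at most $1$ to the inner integral.

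(2) Write the numerator as an integral over $y_1\in e^Ly$ and $y_2\in e^{L'}y$. By \eqref{eq:BCH}, $y_2\in e^{2(L+L')}y_1\subset e^{4(L+L')}y$. For fixed $y_1,y_2$, the point $y$ ranges over $X_s\cap e^Ly_1\cap e^{L'}y_2$. By \eqref{eq:BCH} and injectivity, this set lies in $e^{3(L\cap L')}y$ for each of its points $y$. So the integral in $y$ is at most $1/\nu(e^{2(L+L')}y_1)$. Now integrate in $y_2$ and then in $y_1$.
\end{proof}

If $y$ has law $\nu$ and the boxes $L\subset L'$ are independent of $y$, we conclude that
\begin{equation}\label{eq:mono}
f_{\nu'}(y,L')\preceq f_\nu(y,L),\qquad f_\nu(y,L)\le f_\nu(y,L')+\log\frac{\vol(L')}{\vol(L)}.
\end{equation}
Call two random boxes \emph{comparable} if each lies in $\sK$ times the other, where $\log\sK\preceq0$. By \eqref{eq:mono}, comparable boxes can be interchanged in any relation $\preceq$.

\subsection{One step of the walk}
Write $f_j(L)=f_{\nu_j}(x_j,L)$.

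\begin{lemma}\label{lem:step}
There are $c_0>0$ and a finitely supported random vector $\xi\in[-1,1]^I$, independent of $s$ and $N$, such that $\E\xi_i=-c_0$ for $i\in I_\fh$, $\E\xi_i=0$ for $i\in I_\fr$, and for every admissible $r$,
\[
f_{j+1}(\Lambda_r)\preceq\E_\xi f_j(\Lambda_{r+\xi}).
\]
\end{lemma}

\begin{proof}
\emph{Step 1. Invariance along $U$.} Put $L_U=a_s(\Lambda_r\cap\fu)$ and $\Lambda^+=\Lambda_r+L_U$. Let $\bar\nu$ be the average of $e^w\nu_{j+1}$ over $w\in L_U$. Translating $B_1^U$ by an element of $\exp(\Lambda_r\cap\fu)$ changes it by a set of measure $\ll e^{-s}$. So $\bar\nu$ and $\nu_{j+1}$ are $O(e^{-s})$-close in total variation. We apply \eqref{eq:mono} with $\nu=\bar\nu$ and transfer the result to $\nu_{j+1}$, getting $f_{j+1}(\Lambda_r)\preceq f_{\bar\nu}(x_{j+1},\Lambda_r)$.

Let $y\in X_s$ and $y'\in X$. By \eqref{eq:BCH}, the set $\{w\in L_U:e^wy'\in e^{\Lambda_r}y\}$ is empty unless $y'\in e^{2\Lambda^+}y$, and its differences lie in $3\Lambda_r\cap\fu$. So it fills a proportion $\ll\vol(\Lambda_r)/\vol(\Lambda^+)$ of $L_U$. Hence $f_{\bar\nu}(y,\Lambda_r)\le f_{\nu_{j+1}}(y,2\Lambda^+)+O(1)$.

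Write $x_{j+1}=a_sux_j$. Given $u$, this point has law $a_su\nu_j$. Using \eqref{eq:mono} once more,
\begin{equation}\label{eq:pullback}
f_{j+1}(\Lambda_r)\preceq f_{\nu_{j+1}}(x_{j+1},2\Lambda^+)\preceq f_{a_su\nu_j}(x_{j+1},\Lambda^+)=f_j(u^{-1}a_{-s}\Lambda^+).
\end{equation}

\emph{Step 2. Filtrations.} Let $\Sigma\subset[-1,1]$ be the set of eigenvalues of $\ad\mathbf a$. A \emph{filtration} is a family $W$ of subspaces $W_{i,\mu}\subset V_i$, $i\in I$, $\mu\in\Sigma$, increasing in $\mu$ and ending with $V_i$. It defines the box
\[
L(W)=\sum_{i,\mu}e^{-(r_i+\mu)s}\{w\in W_{i,\mu}:\|w\|\le1\}.
\]
An adapted orthonormal basis shows two things. First, up to a bounded factor $L(W)$ is cut out by the inequalities $\dist(w_i,\sum_{\mu'<\mu}W_{i,\mu'})\le e^{-(r_i+\mu)s}$. Second, $\log\vol L(W)$ is, up to $O(1)$, an affine function of the dimensions of the $W_{i,\mu}$.

Let $W^0_{i,\mu}$ be the sum of the eigenspaces in $V_i$ with eigenvalue at most $\mu$, except that $W^0_{i,\mu}=V_i$ if $i\in I_\fh$ and $\mu\ge0$. This filtration is $P^-$-invariant, and $u^{-1}a_{-s}\Lambda^+$ is comparable to $L(u^{-1}W^0)$. For a word $\omega\in\{\cap,+\}^l$ and $\mathbf h\in H^{2^l}$ define $W^\omega(\mathbf h)$ by $W^\varnothing(h)=h^{-1}W^0$ and, termwise,
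\[
W^{\omega\cap}(\mathbf h,\mathbf h')=W^\omega(\mathbf h)\cap W^\omega(\mathbf h'),\qquad W^{\omega+}(\mathbf h,\mathbf h')=W^\omega(\mathbf h)+W^\omega(\mathbf h').
\]

Let $W=W^\omega(\mathbf u)$ and $W'=W^\omega(\mathbf u')$, where all entries of $\mathbf u,\mathbf u'$ are uniform in $B_1^U$ and independent of each other and of $x_j$. We claim that
\begin{equation}\label{eq:uncross}
f_j(L(W))+f_j(L(W'))\preceq f_j(L(W\cap W'))+f_j(L(W+W')).
\end{equation}
Let $\sK\ge1$ be least such that each pair $(E,E')=(W_{i,\mu},W'_{i,\mu})$ satisfies
\[
\dist(\cdot,E\cap E')\le\sK\max\{\dist(\cdot,E),\dist(\cdot,E')\}
\]
and each unit vector of $E+E'$ is a sum of vectors of $E$ and $E'$ of norm at most $\sK$. Then $L(W)\cap L(W')$ and $L(W)+L(W')$ agree with $L(W\cap W')$ and $L(W+W')$ up to a factor $O(\sK)$. Now $\sK$ is a finite semialgebraic function of $(\mathbf u,\mathbf u')$ which does not involve $s$. It therefore satisfies an equation $\sum_{n\ge0}p_n\sK^{-n}=0$ with polynomial coefficients and $p_0\ne0$. Thus $\sK^{-1}\gg_\omega|p_0|$, and $\log\sK\preceq0$ by \eqref{eq:remez}. The claim follows from Lemma \ref{lem:density}(2), the volumes cancelling by the dimension formula.

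Applying \eqref{eq:uncross} in $l$ rounds, we get for $\mathbf u=(u_1,\dots,u_{2^l})$
\begin{equation}\label{eq:rounds}
\sum_{n=1}^{2^l}f_j(L(u_n^{-1}W^0))\preceq\sum_{\omega\in\{\cap,+\}^l}f_j(L(W^\omega(\mathbf u))).
\end{equation}

\emph{Step 3. Polarization.} The subspace $W^\omega_{i,\mu}(\mathbf u)$ is generically a rational function of $\mathbf u\in U^{2^l}$, so its dimension $d^\omega_{i,\mu}$ is constant almost everywhere. Since $d^{\omega\cap}+d^{\omega+}=2d^\omega$, these dimensions form a bounded integer martingale along a uniformly random infinite word.

Suppose $d_{i,\mu}^{\omega+}=d_{i,\mu}^\omega$. Then two independent copies of $W_{i,\mu}^\omega$ coincide, so this subspace is constant almost everywhere on $U^{2^l}$. By the $P^-$-invariance of $W^0$, it is constant almost everywhere on $H^{2^l}$. As $W^\omega(\mathbf hh)=h^{-1}W^\omega(\mathbf h)$ for $h\in H$, it is $H$-invariant, hence equal to $0$ or $V_i$.

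So each martingale moves by at least $1$ at every step until it is absorbed at $0$ or $\dim V_i$. The variances are bounded, so all the martingales are absorbed by time $l$ with probability $1-O(1/l)$. Let $\xi_i$ be the least $\mu$ for which the limit is $\dim V_i$. Then $\mathbb P(\xi_i\le\mu)=\dim W^0_{i,\mu}/\dim V_i$. For $i\in I_\fr$ this gives $\E\xi_i=0$, since $\mathbf a$ has trace zero on $V_i$. For $i\in I_\fh$ it gives $\xi_i\in[-1,0]$ and $\E\xi_i<0$.

If all martingales are absorbed at $\omega$, then $L(W^\omega(\mathbf u))$ is comparable to $\Lambda_{r+\xi}$. For the other words, \eqref{eq:mono} gives $f_j(L(W^\omega(\mathbf u)))\preceq f_j(\Lambda_{r+\xi})+Cs$ for every value of $\xi$. Hence \eqref{eq:rounds} yields
\begin{equation}\label{eq:average}
2^{-l}\sum_{n=1}^{2^l}f_j(L(u_n^{-1}W^0))\preceq\E_\xi f_j(\Lambda_{r+\xi})+Cs/l.
\end{equation}
Given $\epsilon>0$, take $l>2C/\epsilon$. Let $\pi$ be the probability that $f_j(L(u^{-1}W^0))$ exceeds $\E_\xi f_j(\Lambda_{r+\xi})+\epsilon s$. Conditioning on $x_j$ and using Jensen's inequality, this happens for all of $u_1,\dots,u_{2^l}$ with probability at least $\pi^{2^l}$. By \eqref{eq:average}, $\pi^{2^l}\le e^{-\eta s}$ for some $\eta=\eta(\epsilon)>0$. With \eqref{eq:pullback}, this proves the required relation.

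Finally let $c_0=\min_{i\in I_\fh}|\E\xi_i|$. Adding nonnegative constants to the $\xi_i$, $i\in I_\fh$, makes their means equal to $-c_0$. By \eqref{eq:mono} the relation persists.
\end{proof}

\subsection{Proof of Proposition \ref{pro:saturation}}
We may assume $S\ne\varnothing$. Let $r^{(j)}$ be the random walk in $\R^I$ started at $r^{(0)}=(N,\dots,N)$ with increments distributed as $\xi$. Put $\bar r^{(j)}=\E r^{(j)}$ and $J=\lfloor(N-2M)/c_0\rfloor$. For $j\le J$, every $r$ with $\|r-\bar r^{(j)}\|_\infty\le M$ is admissible. Let $\tau$ be the first time at which $\|r^{(j)}-\bar r^{(j)}\|_\infty>M$. By Kolmogorov's inequality, $\mathbb P(\tau\le J)\ll J/M^2\ll M/N$.

Put $\tau'=\min\{\tau,J\}$. Iterating Lemma \ref{lem:step} gives
\[
f_n(\Lambda_{r^{(0)}})\preceq\E f_{n-\tau'}(\Lambda_{r^{(\tau')}}),
\]
where the expectation is over the walk in $\R^I$ only. If $\tau\le J$, we use the trivial bound $CNs$ for the integrand. Otherwise $\Lambda_{r^{(J)}}$ is contained in $\Lambda_*=\Lambda_{\bar r^{(J)}-M}$, with volume ratio at most $e^{CMs}$. Also $0\preceq f_{n-J}(\Lambda_*)$, by \eqref{eq:mono} with $\nu'=m$. Therefore
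\[
f_n(\Lambda_{r^{(0)}})\preceq f_{n-J}(\Lambda_*)+CMs.
\]

Let $\nu'$ be the normalized restriction of $m$ to $B_\delta S$. For $y\in S\cap X_s$ we have $f_{\nu'}(y,\Lambda_{r^{(0)}})\ge-\log m(B_\delta S)-O(1)$. So by \eqref{eq:mono}, outside an event of probability $e^{-\eta s}$, $x_n\in S$ implies that $x_{n-J}$ lies in
\[
S'=\bigl\{y\in X_s:\nu_{n-J}(e^{\Lambda_*}y)\ge e^{-CMs}\vol(\Lambda_*)/m(B_\delta S)\bigr\}.
\]
A maximal disjoint family of sets $e^{\Lambda_*}y$, $y\in S'$, has at most $e^{CMs}m(B_\delta S)/\vol(\Lambda_*)$ members, and the corresponding sets $e^{3\Lambda_*}y$ cover $S'$. The box $\Lambda_*$ has size at least $e^{-(M+1)s}$ along $\fh$ and size $e^{Ms}\delta$ along $\fr$. Hence $B_2^HB_{e^s\delta}e^{3\Lambda_*}\subset B_3^HB_{Ce^{Ms}\delta}$ has Haar measure at most $e^{CMs}\vol(\Lambda_*)$. The proposition follows.\qed

\section{Almost periods and high dimension}\label{sec:dimension}
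Define
\[
\cM(k)=\inf\bigl\{m(B_\delta S):\ \sP^n(x,S)\ge e^{-s/k}\text{ for some }x\in\cR_k\text{ and }n\ge k^2\bigr\},
\]
with $\inf\varnothing=1$. In this section we prove that every such $S$ has dimension at least $\dim G-CN^{-1/3}$ at scale $\delta$.

\begin{theorem}\label{thm:dimension}
There is $k_*=k_*(N)$ such that, for each large $s$, some $k\le k_*$ satisfies $\cM(k)\ge e^{-CMs}$.
\end{theorem}

It follows from two propositions. The first produces an almost period, and the second shows that a set with an almost period is large.

\begin{proposition}\label{pro:period}
Let $k$ be sufficiently large, and let $k'$ be sufficiently large in terms of $k$ and $N$. Suppose $x\in\cR_{k'}$, $n\ge k'^2/2$, and $S'$ is a Borel set with $\sP^n(x,S')\ge\frac12e^{-s/k'}$. Then there are $y\in\cR_k$ and $z=e^w$, with $\|w\|\le e^{-4s}$ and $\|w_\fr\|\ge e^{-9s}$, such that
\[
\sP^{k^2}\bigl(y,\{p\in B_1^HS':zp\in B_\delta B_1^HS'\}\bigr)\ge e^{-s/k}.
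\]
\end{proposition}

\begin{proposition}\label{pro:growth}
Let $\sK\ge2$, and let $z=e^w$ with $\|w\|$ sufficiently small and $\|w_\fr\|\ge\sK^{-1}$. Let $\cA\subset\{\hgt\le\sK\}$ be a nonempty open set such that $m(B_1^H\cA)$ and $m(B_1^Hz\cA)$ are at most $\sK m(\cA)$. Then $m(\cA)\ge\sK^{-C}$.
\end{proposition}

\begin{proof}[Proof that Propositions \ref{pro:period} and \ref{pro:growth} imply Theorem \ref{thm:dimension}]
Let $k\ge A$ be large. By Proposition \ref{pro:regular}(4), the sets in the definition of $\cM(k)$ meet $X_s$, so $\cM(k)\gg\delta^{\dim G}$. Let $k'$ be large in terms of $k$ and $N$. We claim that
\begin{equation}\label{eq:increment}
\cM(k')\ge e^s\cM(k)\qquad\text{or}\qquad\cM(k')\ge e^{-CMs}.
\end{equation}
Since $\cM\le1$, the first alternative cannot occur $N\dim G+1$ times in a row as we pass from $k$ to $k'$ repeatedly. So the claim implies the theorem.

Suppose the first alternative fails and $\cM(k')<1$. Choose $S,x,n$ as in the definition of $\cM(k')$ with $m(B_\delta S)\le2\cM(k')$. Proposition \ref{pro:saturation} gives a set $S'$, and Proposition \ref{pro:period} applies to it at time $n-J$. Let
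\[
\cA=B_\delta\{p\in B_1^HS':zp\in B_\delta B_1^HS'\}.
\]
By the definition of $\cM(k)$, we have $m(\cA)\ge\cM(k)\ge\frac12e^{-s}m(B_\delta S)$. On the other hand, $B_1^H\cA$ and $B_1^Hz\cA$ lie in $B_2^HB_{e^s\delta}S'$, whose measure is at most $e^{CMs}m(B_\delta S)$. Thus Proposition \ref{pro:growth} applies with $\sK=e^{CMs}$. It gives $m(\cA)\ge e^{-CMs}$, hence $m(B_\delta S)\ge e^{-CMs}$ with a larger $C$. This proves \eqref{eq:increment}.
\end{proof}

\subsection{Existence of an almost period}
Put $\lambda_i=\lambda_{V_i}(\mathbf a)\in(0,1]$ and $\lambda_*=\min_{i\in I}\lambda_i$. For $j\ge0$ define a norm on $\fg$ by
\[
\|w\|_j=\max_{i\in I}e^{\lambda_ijs}\|w_i\|.
\]
By Lemma \ref{lem:expand}, $\|w\|_j\asymp\sup_{u\in B_4^U}\|a_{js}uw\|$. Hence $\|[w,w']\|_j\ll\|w\|_j\|w'\|_j$, and for $w,w'$ small in this norm,
\begin{equation}\label{eq:BCH2}
\|\log(e^we^{w'})-w-w'\|_j\ll\|w\|_j\|w'\|_j.
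\end{equation}
Bounded elements of $H$ distort $\|\cdot\|_j$ by a bounded factor. We use the fine and coarse neighbourhoods
\[
\cN_j=\exp\{w:\|w\|_j\le e^{-8s}\},\qquad\cN'_j=\exp\{w:\|w\|_j\le e^{-5s}\}.
\]
The sets $B_1^H\cN_j$ and $B_1^H\cN'_j$ are \emph{doubling}, uniformly in $j$ and $s$: by \eqref{eq:BCH2}, after multiplying the two radii by constants we can cover either version by $O(1)$ right translates of the other. Also, for $h\in B_2^H$,
\begin{equation}\label{eq:finecoarse}
(a_sh)^{-1}\cN_{j-1}(a_sh)\subset\cN_j'.
\end{equation}

\begin{proof}[Proof of Proposition \ref{pro:period}]
Put $k_1=Ak$ and $c_1=\lambda_*/(4A^4)$. Choose $j_0$ large in terms of $k$ and $N$. Let $j_1$ be a large constant multiple of $j_0$, and let $k'$ be large in terms of $k$ and $j_1$. Put $\zeta=e^{-2s/k'}$ and define
\[
Z_0=S',\qquad Z_j=\{y\in\cR_{k_1}:\sP(y,Z_{j-1})\ge\zeta\}.
\]
Then $\sP^j(y,S')\ge\zeta^j$ for $y\in Z_j$. By Proposition \ref{pro:regular}(2) and \eqref{eq:law}, for $j\le j_1$,
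\[
\sP^{n-j}(x,Z_j)\ge\sP^{n-j+1}(x,Z_{j-1})-\zeta-e^{-s/(Ak_1)}.
\]
Hence $\sP^{n-j_1}(x,Z_{j_1})\ge\frac12e^{-s/k'}-2j_1\zeta\ge2\zeta$. For $j\ge1$, let $\mathsf n_j$ be the least number of sets $B_1^H\cN_jp$, $p\in X$, needed to cover $Z_j$.

\emph{Step 1. The numbers $\mathsf n_j$ grow.} Since $Z_{j_0}\subset X_s$, we have $\mathsf n_{j_0}\le e^{Cj_0s}$. Let $l=\lfloor\lambda_*j_1/A^3\rfloor$, so that $\cN_{j_1}\subset B_{e^{-A^3ls}}$. At time $n-j_1-l$ the walk lies in $\cR_{Al}$ with probability at least $1-\zeta$, by Proposition \ref{pro:regular}(2). So Proposition \ref{pro:regular}(3) gives $2\zeta\le\zeta+\mathsf n_{j_1}e^{-ls/A}$, whence $\mathsf n_{j_1}\ge e^{3c_1j_1s}$. As $j_1/j_0$ is large, there is $j\in(j_0,j_1]$ with
\begin{equation}\label{eq:jump}
\mathsf n_j>e^{2c_1s}\mathsf n_{j-1}.
\end{equation}
We fix this $j$.

\emph{Step 2. Few coarse sets cover $Z_j$.} Choose a maximal family of points $p_i\in Z_j$ for which the sets $B_2^H\cN'_jp_i$ are disjoint. Let
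\[
F_i=\{h\in B_2^H:a_shp_i\in B_1^HZ_{j-1}\}.
\]
This set contains $qu$ whenever $q\in P^-$ is small, $u\in B_1^U$ and $a_sup_i\in Z_{j-1}$. So $\mu_H(F_i)\gg\zeta$. The sets $\cN_{j-1}a_sF_ip_i$ are disjoint by \eqref{eq:finecoarse}, and they lie in $\cN_{j-1}B_1^HZ_{j-1}$.

Put $\varpi=\mu_{G/H}(\cN_{j-1}H)$. Integrating along the fibres of $G\to G/H$ gives $\mu_G(\cN_{j-1}a_sF_i)\ge\varpi\mu_H(F_i)$ and $\mu_G(B_1^H\cN_{j-1})=\mu_G(\cN_{j-1}B_1^H)\ll\varpi$. The map $g\mapsto gp_i$ has multiplicity $\ll e^{Cs/k_1}$ on $a_sB_2^H\cN_j'$. Thus each of the disjoint sets has measure $\gg e^{-Cs/k_1}\zeta\varpi$, while $m(\cN_{j-1}B_1^HZ_{j-1})\ll\mathsf n_{j-1}\varpi$ by doubling. So there are $\ll e^{Cs/k_1}\zeta^{-1}\mathsf n_{j-1}$ points $p_i$.

Fix a small constant $\beta>0$. Since $k$ and $k'$ are large, maximality and doubling show that $Z_j$ is covered by at most $e^{c_1s}\mathsf n_{j-1}$ sets $B_\beta^H\cN_j'p$.

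\emph{Step 3. Two nearby points with a common future.} By \eqref{eq:jump}, the part of $Z_j$ in one of the sets $B_\beta^H\cN_j'p$ cannot be covered by $e^{c_1s}$ sets $B_1^H\cN_jp'$. Choose successively points $y_1,y_2,\dots$ in this part, at least $e^{c_1s}\ge\zeta^{-2j}$ of them, with $y_{i'}\notin B_1^H\cN_jy_i$ for $i<i'$. Write $y_i=h_ig_ip$ with $h_i\in B_\beta^H$ and $g_i\in\cN_j'$. Put $y_i'=g_ip$ and
\[
E_i=\{u\in B_3^U:a_{js}uy_i'\in B_1^HS'\}.
\]
For $u\in B_2^U$ we have $uh_i=qu'$, where $q\in P^-$ has size $O(\beta)$ and $u\mapsto u'$ is $C^1$-close to the identity. As $\sP^j(y_i,S')\ge\zeta^j$, \eqref{eq:law} gives $m_U(E_i)\ge\zeta^j/2$. The sum of these measures is large. So by Cauchy--Schwarz there are $i<i'$ such that $E=E_i\cap E_{i'}$ has measure $\gg\zeta^{2j}$.

Write $g_{i'}g_i^{-1}=e^{w'}$, so that $y'_{i'}=e^{w'}y_i'$ and $\|w'\|_j\ll e^{-5s}$. By \eqref{eq:BCH2}, $e^{w'}=e^{w'_\fh}e^{w''}$ with $\|w''-w'_\fr\|_j\ll e^{-10s}$. Now
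\[
y_{i'}=(h_{i'}e^{w'_\fh}h_i^{-1})\exp(h_iw'')y_i\notin B_1^H\cN_jy_i.
\]
This forces $\|w''\|_j\gg e^{-8s}$, and hence $\|w'_\fr\|_j\gg e^{-8s}$. Put $z(u)=\exp(a_{js}uw')$. For $u\in E$, both $a_{js}uy_i'$ and its image under $z(u)$ lie in $B_1^HS'$.

\emph{Step 4. Freezing the displacement.} Let $t=(j-k^2)s$, and for $u_0\in B_4^U$ put $y=a_tu_0y_i'$. After $k^2$ steps, the walk started at $y$ is at
\[
a_{js}uy_i',\qquad u=(a_{-t}u^{(k^2)}a_t)u_0.
\]
The factor in parentheses lies in $B_\delta$, because $j_0$ is large. By Fubini,
\[
\int_{B_4^U}\mathbb P(u\in E)\,du_0=m_U(E)\gg\zeta^{2j}.
\]
Since $y_i'\in B_1^H\cR_{k_1}$ and $t\ge Ak_1s$, the $u_0$ with $y\notin\cR_k$ have measure at most $e^{-s/(Ak)}$ by Proposition \ref{pro:regular}(2). Those with $\|a_{js}u_0w'_\fr\|<e^{-9s}$ have measure $\ll e^{-cs}$ by Lemma \ref{lem:expand}. Both measures are at most $\zeta^{3j_1}$, because $k'$ is large. So some $u_0$ outside these two sets has $\mathbb P(u\in E)\ge\zeta^{3j_1}\ge e^{-s/k}$.

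Take this $u_0$ and $z=z(u_0)$. Then $\log z$ satisfies the required bounds. Since $u$ and $u_0$ preserve each $V_i$, we have $\|a_{js}uw'-a_{js}u_0w'\|\ll\delta\|w'\|_j$. Thus $z\in B_\delta z(u)$ for every value of $u$, and the proposition follows.
\end{proof}

\subsection{Sets with an almost period}
\begin{proof}[Proof of Proposition \ref{pro:growth}]
Let $\ell=2\dim G$. Put $\iota_i(h)=h$ for even $i$ and $\iota_i(h)=z^{-1}hz$ for odd $i$. With $\epsilon=\mu_H(B_1^H)/(2\ell\sK)$, define $\cA_0=\cA$ and
\[
\cA_i=\bigl\{p\in\cA_{i-1}:\mu_H\{h\in B_2^H:\iota_i(h)p\in\cA_{i-1}\}\ge\epsilon\bigr\}.
\]
The function $p\mapsto\mu_H\{h\in B_1^H:\iota_i(h)p\in\cA_{i-1}\setminus\cA_i\}$ is at most $\epsilon$ everywhere. It vanishes off $\iota_i(B_1^H)\cA$, which has measure at most $\sK m(\cA)$. Integrating it gives $m(\cA_{i-1}\setminus\cA_i)\le m(\cA)/(2\ell)$. So there is a point $p\in\cA_\ell$. Put $\Psi_z(\mathbf h)=\iota_1(h_1)\cdots\iota_\ell(h_\ell)$. Then
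\[
\mathsf E=\{\mathbf h\in(B_2^H)^\ell:\Psi_z(\mathbf h)p\in\cA\}
\]
has measure at least $\epsilon^\ell\ge\sK^{-C}$.

Let $\mathsf J(w,\mathbf h)=\det(d\Psi_z\,d\Psi_z^*)$, computed in right invariant frames. It is a polynomial in the entries of $\Ad_z^{\pm1}$ and the $\Ad_{h_i}$. If $w$ is small and $w_\fr\ne0$, then $z^{-1}\fh\ne\fh$, so these two algebras generate $\fg$. The Zariski closures of the sets $(z^{-1}HzH)^n$ are irreducible and increasing. They stabilize at a group by $n=\dim G$, and this group contains $G$. Hence $\mathsf J(w,\cdot)$ is not identically zero.

Thus the analytic function $w\mapsto\int_{(B_2^H)^\ell}\mathsf J(w,\mathbf h)\,d\mathbf h$ vanishes near $0$ only on $\fh$. By \L ojasiewicz's inequality it is $\gg\|w_\fr\|^C$. By \eqref{eq:remez}, $\mathsf J\ge\sK^{-C}$ on half of $\mathsf E$. Cover this half by polynomially many (in $\sK$) balls centred on it, of radius $\sK^{-C'}$ with $C'$ large. The second derivatives of $\Psi_z$ are bounded. So on each ball $\Psi_z$ is a submersion, and it pushes Haar measure to a measure of density at most $\sK^C$. It follows that $\mu_G(\Psi_z(\mathsf E))\ge\sK^{-C}$. Since $\hgt(p)\le\sK$, also $m(\cA)\ge\sK^{-C}$.
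\end{proof}

\section{Effective equidistribution of $U$-orbits from high dimension}\label{sec:EE}
\begin{proof}[Proof of Theorem \ref{thm:EE}]
We may assume that $\int\phi\,dm=0$ and that $\phi,\varphi$ have Lipschitz norm at most $1$. Let $t=Ns/3$, so that $\delta=e^{-3t}$. The function $F$ of Lemma \ref{lem:gap} satisfies $\|F\|_2\ll e^{-2c_2t}$ for some $c_2\in(0,1)$, and $\|F\|_\Lip\ll e^t$. Let $S=\{|F|>2e^{-c_2t}\}$. Then $|F|>e^{-c_2t}$ on $B_\delta S$, so
\[
m(B_\delta S)\ll e^{-2c_2Ns/3}.
\]
Fix $N$ so large that $2c_2N/3>CN^{2/3}+1$, with $C$ from Theorem \ref{thm:dimension}. For the $k\le k_*$ of that theorem we get $m(B_\delta S)<\cM(k)$. Therefore $\sP^{k^2}(y,S)<e^{-s/k}$ for all $y\in\cR_k$, and
\begin{equation}\label{eq:small}
|\sP^{k^2}F(y)|\ll e^{-cs}\qquad(y\in\cR_k).
\end{equation}
From now on $N$ and $k_*$ are constants. Note that $k$ does not depend on $\phi$.

Let $s=c_3\log R$ with $c_3$ small, and $Q=e^{ks}$. Suppose $\sd_Q(x_0)<e^{-(1-\varepsilon)\lambda(v)}$. Then there is $x\in Y_Q$ within that distance of $x_0$. If $c_3$ and $\kappa_0$ are small, Lemma \ref{lem:isolation} gives $\vol(Hx)\le R$. This is (2).

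Otherwise put $t_1=t+k^2s$ and $v'=v-t_1\mathbf a$. Since $\|v\|\gg_{\cC,\varepsilon}\log R$, the vector $v'$ lies in a slightly larger regular cone, and $(1-\frac\varepsilon2)\lambda(v')\ge(1-\varepsilon)\lambda(v)$. By Proposition \ref{pro:regular}(1) and \eqref{eq:small},
\[
\int_{B_1^U}\sP^{k^2}F(a_{v'}ux_0)\varphi(u)\,du\ll_{\cC,\varepsilon}\hgt(x_0)^Ce^{-cs}.
\]
Now $\sP^{k^2}F(y)=\E\,\phi(a_{t_1}u'y)$ for a random $u'\in B_3^U$. So the left side equals
\[
\E\int_{B_1^U}\phi\bigl(a_v(a_{-v'}u'a_{v'})ux_0\bigr)\varphi(u)\,du.
\]
The element $a_{-v'}u'a_{v'}$ is within $e^{-s}$ of the identity, and a change of variable removes it at the cost $O(e^{-s})$. For small $\kappa_0$ this gives (1).
\end{proof}

\section{Sharp volume asymptotics for Riemannian skew balls}\label{sec:volume}
This section does not involve $\Gamma$. For $p,q\in G/K$ put
\[
\mathsf V_T(p,q)=\mu_H\{h\in H:d(p,hq)<T\}.
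\]
The points $p,q$ range over a compact set, on which the constants may depend, and $T$ is large.

\begin{theorem}\label{thm:volume}
There are continuous $H\times H$-invariant functions $\alpha>0$ and $\alpha'\ge0$ with
\[
\frac{\mathsf V_T(p,q)}{\mu_H(H_T)}=\alpha(p,q)-\alpha'(p,q)T^{-\vartheta}+O(T^{-2\vartheta}+e^{-cT}).
\]
If $\vartheta<\infty$, then for every $q$ we have $\alpha'(p,q)>0$ for almost every $p$. Moreover, for $0<\beta<1$,
\begin{equation}\label{eq:shell}
\mathsf V_{T+\beta}(p,q)-\mathsf V_{T-\beta}(p,q)\ll(\beta+e^{-cT})\mu_H(H_T).
\end{equation}
\end{theorem}

\subsection{A formula with exponentially small error}
Let $\delta_H=\|2\rho_H\|$, so that $2\rho_H(v)=\delta_H\langle v,v_H\rangle$. In the coordinates $h=k_1a_vk_2\in K_H\exp(\fa^+)K_H$, the density of $\mu_H$ is a product of hyperbolic sines of the positive roots. It is $\ll e^{2\rho_H(v)}$, and on a regular cone it equals $c_He^{2\rho_H(v)}(1+O(e^{-c\|v\|}))$. Consequently, for each $\tau>0$ there is $c_\tau>0$ with
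\begin{equation}\label{eq:concentration}
\mu_H\{k_1a_vk_2:\|v\|\le T+O(1),\ \|v-Tv_H\|>\tau T\}\ll_\tau e^{(\delta_H-c_\tau)T}.
\end{equation}

Let $\fg=\mathfrak k\oplus\fp$ be the Cartan decomposition, with $\fa\subset\fp$. Put
\[
\fb=\fa\cap v_H^\perp,\qquad\fp_0=\{w\in\fp:[w,v_H]=0,\ w\perp v_H\},\qquad\cY=\exp(\fp_0)o.
\]
The union of the geodesics parallel to $\exp(\R v_H)o$ is the totally geodesic product $\R\times\cY$. Let $N^\pm<G$ be the horospherical subgroups expanded and contracted by $a_{v_H}$. The maps $(n,b,y)\mapsto na_{bv_H}y$ are diffeomorphisms $N^\pm\times\R\times\cY\to G/K$; see \cite[Chapter 2]{Ebe96}. Write
\[
p=n^+a_{b^+v_H}p',\qquad q=n^-a_{b^-v_H}q'
\]
accordingly. Put $b(p,q)=b^--b^+$, and $\ell_{p,q}(w)=d(p',a_wq')=\|w\|+O(1)$ for $w\in\fb$.

Fix a small $\tau$, and let $v=tv_H+w$ with $w\in\fb$ and $|t-T|,\|w\|\le\tau T$. Then $a_vn^-a_{-v}$ and $a_{-v}n^+a_v$ are within $O(e^{-cT})$ of the identity. Hence
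\[
d(p,a_vq)=\sqrt{(t+b(p,q))^2+\ell_{p,q}(w)^2}+O(e^{-cT}).
\]
Integrating in $t$ and using \eqref{eq:concentration}, we obtain
\begin{equation}\label{eq:exact}
\mathsf V_T(p,q)=\frac{c_H}{\delta_H}\iint e^{-\delta_Hb(k_1p,k_2q)}\,\mathsf I_T(\ell_{k_1p,k_2q})\,dk_1dk_2+O(e^{(\delta_H-c)T}),
\end{equation}
where $dk_i$ is the probability Haar measure on $K_H$ and
\[
\mathsf I_T(\ell)=\int_{w\in\fb,\ \|w\|\le\tau T}e^{\delta_H\sqrt{T^2-\ell(w)^2}}\,dw.
\]
If $\fb=0$, the integral means evaluation at $0$. Moving the boundary of the domain by $O(1)$ affects only the error term. Write $\mathsf I_T=\mathsf I_T(\|\cdot\|)$, which corresponds to $p=q=o$. Then $\mathsf I_T(\ell_{p,q})\asymp\mathsf I_T\asymp T^{\frac12\dim\fb}e^{\delta_HT}$. The exponent in the integrand has bounded derivative in $T$, so \eqref{eq:exact} implies \eqref{eq:shell}.

\subsection{Proof of Theorem \ref{thm:volume}}
It suffices to show that
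\begin{equation}\label{eq:ratio}
\mathsf I_T(\ell_{p,q})/\mathsf I_T=1-\mathsf e(p',q')T^{-\vartheta}+O(T^{-2\vartheta}+e^{-cT})
\end{equation}
with $\mathsf e\ge0$ continuous, and that if $\vartheta<\infty$ then $\mathsf e(\cdot,q')$ vanishes only on a null subset of $\cY$. Indeed, \eqref{eq:exact} then gives the expansion, whose coefficients are $H\times H$-invariant because $\mathsf V_T$ is. The coefficient $\alpha'$ is the integral of a nonnegative continuous function of $(k_1,k_2)$, so it is positive whenever $\mathsf e(p',q')>0$.

The integrand of $\mathsf I_T$ is $e^{\delta_HT}e^{-\delta_H\|w\|^2/(2T)}(1+O(\|w\|^4T^{-3}))$. For the radial probability measure it defines on $\fb$ we therefore have
\begin{equation}\label{eq:moments}
\E\|w\|^2\ll T,\qquad\E\|w\|=c_*T^{1/2}+O(T^{-1/2}),
\end{equation}
where $c_*>0$ if $\fb\ne0$.

\emph{Case 1: $(G,H)$ is not singular.} Then $\fb$ commutes with $\fp_0$. So $\cY=\fb\times\cY_1$ is a Riemannian product, and $\cY_1$ is a point exactly when the real ranks agree. We have $\ell_{p,q}(w)^2=\|w+w_0\|^2+\ell_0^2$, where $w_0\in\fb$ is bounded and $\ell_0$ is the distance between the projections of $p',q'$ to $\cY_1$. Up to the error term, $\mathsf I_T(\ell_{p,q})=\mathsf I_{T'}$ with $T'=\sqrt{T^2-\ell_0^2}$. By \eqref{eq:moments}, $\frac d{dT}\log\mathsf I_T=\delta_H+O(T^{-1})$. This gives \eqref{eq:ratio} with $\mathsf e=\delta_H\ell_0^2/2$. If the ranks agree, then $T'=T$ and only the exponential error remains. Otherwise $\ell_0>0$ for almost every $p'$.

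\emph{Case 2: $(G,H)$ is singular.} Then $\fb$ does not commute with $\fp_0$; in particular $\fb\ne0$. For a unit vector $\omega\in\fb$, let $\beta_\omega(y)=\lim_{r\to\infty}(d(y,a_{r\omega}o)-r)$ be the Busemann function. By nonpositive curvature, $r\mapsto d(y,a_{r\omega}o)^2-r^2$ is convex with asymptotic slope $2\beta_\omega(y)$. Also $d(y,a_{r\omega}o)\ge r+\beta_\omega(y)$. Hence, for $r\ge0$,
\[
0\le d(y,a_{r\omega}o)^2-r^2-2r\beta_\omega(y)\le d(y,o)^2.
\]
Further, $d(\cdot,y_1)^2-d(\cdot,y_2)^2$ is $2d(y_1,y_2)$-Lipschitz, since the inverse of the Riemannian exponential map is $1$-Lipschitz. Take $y_1=a_{r\omega}q'$ and $y_2=a_{r\omega}o$, and compare the values at $p'$ and $o$. We get, uniformly in $\omega$ and $r$,
\[
\ell_{p,q}(r\omega)^2=r^2+2r\bigl(\beta_\omega(p')+\beta_{-\omega}(q')\bigr)+O(1).
\]
So the ratio of the integrands of $\mathsf I_T(\ell_{p,q})$ and $\mathsf I_T$ at $r\omega$ is
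\[
1-\delta_H\frac rT\bigl(\beta_\omega(p')+\beta_{-\omega}(q')\bigr)+O\Bigl(\frac1T+\frac{r^2}{T^2}\Bigr).
\]
By \eqref{eq:moments}, \eqref{eq:ratio} holds with $\mathsf e(p',q')=\delta_Hc_*(\bar\beta(p')+\bar\beta(q'))$, where $\bar\beta$ is the average of $\frac12(\beta_\omega+\beta_{-\omega})$ over the unit sphere of $\fb$. The function $\beta_\omega+\beta_{-\omega}$ is nonnegative, and it vanishes exactly on the geodesics parallel to $\exp(\R\omega)o$. Thus for $w\in\fp_0$ we have $\bar\beta(e^wo)=0$ only if $w$ commutes with $\fb$. These $w$ form a proper subspace of $\fp_0$.\qed

\section{Effective duality and proof of the general theorem}\label{sec:duality}
We now compare the orbit sum with the corresponding integral. The error is a power of $R$ in every rank.

\begin{theorem}\label{thm:duality}
In the setting of Theorem \ref{thm:main}, if (2) fails, then for all $\chi$ and $\psi$ as in (1),
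\[
\Bigl|\sum_{\gamma\in\Gamma_T}\psi(\gamma y_0)-\frac1{\vol(X)}\int_{G_T}\psi(gy_0)\,d\mu_G(g)\Bigr|\ll_{\Omega,\varepsilon}\|\psi\|_{C^{0,\chi}}R^{-\chi\kappa}\mu_H(H_T).
\]
\end{theorem}

\begin{proof}
Implicit constants may depend on $\Omega$ and $\varepsilon$. By Fubini,
\begin{equation}\label{eq:unfold}
\int_{G_T}\psi(gy_0)\,d\mu_G(g)=\int_{G/H}\psi(gH)\,\mathsf V_T(g^{-1}o,g_0^{-1}o)\,d\mu_{G/H}(gH).
\end{equation}

First let $\psi\ge0$ and $\|\psi\|_\Lip\le1$. Fix a nonnegative $f_0\in C_{\mathrm c}^\infty(G)$ with $\int_Hf_0(gh)\,dh=1$ for $g\in\Omega H$. Let $\beta=R^{-c}$, with $c$ small. Let $\omega:\R\to[0,1]$ be $\beta^{-1}$-Lipschitz, equal to $1$ below $T-\beta$ and to $0$ above $T+\beta$. On $H\times X$ define
\[
\Phi(h,x)=\sum_{g:\ g^{-1}\Gamma=x}f_0(g)\psi(gH)\,\omega\bigl(d(o,ghg_0^{-1}o)\bigr).
\]
The equation $g^{-1}\Gamma=hx_0$ means that $g=\gamma g_0h^{-1}$ with $\gamma\in\Gamma$. Unfolding gives
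\begin{align*}
\int_H\Phi(h,hx_0)\,dh&=\sum_{\gamma\in\Gamma}\omega(d(o,\gamma o))\psi(\gamma y_0),\\
\int_H\int_X\Phi(h,x)\,dm(x)\,dh&=\frac1{\vol(X)}\int_G\omega(d(o,go))\psi(gy_0)\,d\mu_G(g).
\end{align*}
The function $\Phi$ is bounded and vanishes unless $d(o,ho)\le T+O(1)$. Also $\|\Phi(h,\cdot)\|_\Lip\ll\beta^{-1}$, and $|\Phi(hb,x)-\Phi(h,x)|\ll\beta$ for $b\in B^H_{\beta^2}$.

Let $\sigma$ be a smooth probability density supported in $B_{\beta^2}^H$, invariant under conjugation by $K_H$, with $\|\sigma\|_\Lip\le\beta^{-C}$. By right invariance of $dh$,
\[
\int_H\Phi(h,hx_0)\,dh=\int_H\int_H\Phi(h,hbx_0)\sigma(b)\,db\,dh+O(\beta\mu_H(H_T)).
\]
Write $h=k_1a_vk_2$ and $k_2bk_2^{-1}=qu\in P^-U$. Since $a_vqa_{-v}\in B_{C\beta^2}$, the inner integral equals
\[
\int_{B_1^U}\Phi(h,k_1a_vuk_2x_0)\varphi(u)\,du+O(\beta),
\]
where the marginal density $\varphi$ has Lipschitz norm at most $\beta^{-C}$.

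By \eqref{eq:concentration} we may discard the $h$ with $\|v-Tv_H\|>\tau T$. If $\tau$ is small in terms of $\varepsilon$, the remaining $v$ lie in a regular cone and satisfy $(1-\frac\varepsilon2)\lambda(v)\ge(1-\varepsilon)\lambda(v_H)T$. Apply Theorem \ref{thm:EE} at $k_2x_0$ with $\varepsilon/2$. Its second alternative is excluded, because $K_H$ acts isometrically on $X$ and (2) fails. So the inner integral is $\int_X\Phi(h,x)\,dm(x)+O(\beta+\beta^{-C}R^{-\kappa_0})$.

Thus the smoothed sum and integral differ by $O(\beta\mu_H(H_T))$. Choose $\omega$ above and below the indicator of $(-\infty,T)$. By \eqref{eq:unfold} and \eqref{eq:shell}, the same bound holds for the sharp cutoff. Splitting into positive and negative parts extends it to all Lipschitz $\psi$. We apply this with $\Omega$ slightly enlarged. In particular, $\#\{\gamma\in\Gamma_T:\gamma y_0\in B_1\Omega H\}\ll\mu_H(H_T)$.

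Finally, a function with $\|\psi\|_{C^{0,\chi}}\le1$ is uniformly within $O(\beta^{\chi/2})$ of a function supported in $B_1\Omega H$ with Lipschitz norm $O(\beta^{-1/2})$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine Theorem \ref{thm:duality}, \eqref{eq:unfold} and Theorem \ref{thm:volume}. By \eqref{eq:nu}, the term $\alpha$ contributes $\hat\nu_{y_0}(\psi)$. The second term defines
\[
d\nu'_{y_0}(gH)=\vol(X)^{-1}\alpha'(g^{-1}o,g_0^{-1}o)\,d\mu_{G/H}(gH).
\]
The error $e^{-cT}$ is at most $R^{-\kappa}$, since $T\gg\log R$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main} and Theorem \ref{thm:special}]
Take $\varepsilon=\frac12$ and $R=e^{cT}$, with $c$ small in terms of $\Omega$ and $\sigma$. For large $T$, the Diophantine condition excludes (2) in Theorem \ref{thm:main}. This proves the corollary.

The lattices in Theorem \ref{thm:special} are arithmetic by Margulis' theorem, so it remains to find $\vartheta$. For $\SO(p,q)^\circ$, the weights of $\fa$ in $\fg$ are differences of the weights $\pm t_1,\dots,\pm t_q$ (and $0$, if $p>q$) of $\R^{p+q}$. The vector $v_H$ is proportional to $(p+q-2i)_{1\le i\le q}$. So the pair is singular exactly when $p=q$, and the real ranks differ. If $H$ has real rank one, the pair is never singular. For $(\SL_n(\mathbb C),\SL_n(\R))$, the nonzero weights are the roots of $H$ and the real ranks agree.
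\end{proof}

\end{document}
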